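\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\F}{\mathbf F}
\newcommand{\OO}{\mathcal O}\newcommand{\BB}{\mathbb B}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}
\newcommand{\sW}{\mathsf W}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Bun}{\mathrm{Bun}}\newcommand{\BC}{\mathrm{BC}}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\RHom}{RHom}
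\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Four}{Four}
\DeclareMathOperator{\CT}{CT}\DeclareMathOperator{\Sw}{Sw}\DeclareMathOperator{\cross}{cr}

\title[The Local Langlands Correspondence for $\GL_n$]
{A Local Proof of the Local Langlands Correspondence\\ for $\GL_n$ over $p$-adic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the local Langlands correspondence for $\GL_n$ over $p$-adic fields by local methods, for all $n$ and all $p$, including the equality of $L$- and epsilon factors of pairs. No automorphic form over a global field and no global functional equation is used.

The map is that of Fargues and Scholze. The principal step is a geometric formula for Rankin--Selberg gamma factors: a cross-ratio of four twists is a holonomy of the determinant of cohomology, along a family of Kummer sheaves on the Fargues--Fontaine curve. This holonomy depends only on an induced representation of the Weil group. Together with stability under highly ramified twists, the formula constructs the Galois epsilon factors and identifies them with the automorphic ones.
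\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The local Langlands correspondence}
The local Langlands correspondence concerns a single local field, but for general $n$ its known proofs pass through automorphic forms over global fields. We give a proof that does not.

Let $F$ be a finite extension of $\Q_p$, with residue field $\F_q$ and Weil group $W_F$. Fix a nontrivial additive character $\psi$. Let $\mathbf A_n$ be the set of classes of irreducible supercuspidal complex representations of $\GL_n(F)$, and let $\mathbf G_n$ be the set of classes of irreducible $n$-dimensional representations of $W_F$. Fargues and Scholze \cite{FS} attach to each $\pi\in\mathbf A_n$, by a local construction, a semisimple $n$-dimensional representation $\varphi_\pi$ of $W_F$.

\begin{theorem}[Local Langlands correspondence]\label{main}
For every $n$, the map $\pi\mapsto\varphi_\pi$ is a bijection $\mathbf A_n\to\mathbf G_n$. For $\pi\in\mathbf A_n$ and $\pi'\in\mathbf A_{n'}$,
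\[
 L(s,\pi\times\pi')=L(s,\varphi_\pi\otimes\varphi_{\pi'}),\qquad
 \varepsilon(s,\pi\times\pi',\psi)=\varepsilon(s,\varphi_\pi\otimes\varphi_{\pi'},\psi).
\]
\end{theorem}

The extension to all irreducible representations and all Frobenius-semisimple Weil--Deligne representations is the usual local consequence of \cite{Zel,JPSS}.

The statement of Theorem~\ref{main} is known by global methods. The problem solved here is to prove it locally. We use no Shimura variety, trace formula, or global $L$-function. We do not use base change, the Jacquet--Langlands correspondence, or the numerical correspondence of \cite{He88}. We do not even assume that the epsilon factor on the right exists; it is constructed in Theorem~\ref{gamma}.

\subsection{Historical background and contribution of this paper}
Langlands set out to construct the Galois epsilon factors locally, and Deligne \cite{De} constructed them globally. Local proofs of Langlands's First and Second Main Lemmas were recently completed by Ueda \cite{U1,U2}, whose stated motivation was a local proof of the correspondence.

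For $p$-adic fields the correspondence was proved by Harris--Taylor, Henniart, and Scholze \cite{HT,He00,Sc13}. All three proofs are global, and so is the identification of their map with $\varphi_\pi$ in \cite[Theorem~IX.7.4]{FS}. Harris \cite{Ha} named a local proof as the foremost remaining problem. Rank two is treated in \cite{Ku,BH2}. Ueda has now given local constructions in ranks three and four \cite{U3,U4}. Ansch\"utz and Le Bras \cite{AL1} proved locally that $\varphi_\pi$ is irreducible for modular supercuspidal representations of $\GL_2$.

We treat all ranks at once, with no division into ramification types. Unlike \cite{U3,U4}, we do not describe the correspondence in terms of types, which Harris also asked for, and we consider only characteristic zero.

Several ingredients are adapted from earlier work. Section~\ref{sec:whit} transports Laumon's construction \cite{Lau,FGV} and Lysenko's Rankin--Selberg method \cite{Ly} to the Fargues--Fontaine curve, using the Fourier transform of \cite{AL2}. The eigensheaves are constructed as in \cite{AL1}. Period sheaves on this curve also appear in \cite{TL}. The passage from symmetric powers to the determinant of cohomology is Deligne's \cite{De74}, as is the reduction to highly ramified twists \cite{De}. Section~\ref{sec:test} is a sheaf version of Howe vectors \cite{Ba}. Section~\ref{sec:completion} uses the ultrametrics of \cite{Hei,BH}. The new idea is the deformation of Sections~\ref{sec:kummer} and~\ref{sec:comparison}, which takes the place of globalization.

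\subsection{Outline of the proof}
Write $\gamma(\chi)$ for the gamma factor of a pair twisted by a character $\chi$. For highly ramified $\chi$ it depends only on central characters. We must therefore pass from such a $\chi$ to the trivial character.

Consider the curve $Y=\mathrm{Div}^1$, whose local systems are the representations of $W_F$. We construct a rank-one sheaf $L$ on $Y$, ramified at two points $x_1,x_2$. When $x_1=x_2$ it is trivial. If $x_1$ travels along a suitable loop and returns to $x_2$, it becomes a highly ramified character $\kappa$.

The Rankin--Selberg functional equation deforms along this family. At the two ends it is the classical equation, with constants $\gamma(1)$ and $\gamma(\kappa)$. In between, it describes the determinant of $H^1(Y,V\otimes L)$, where $V$ is the tensor product of the parameters. Comparing with a second twist $\xi$, we find that
\[
 \frac{\gamma(1)\gamma(\kappa\xi)}{\gamma(\kappa)\gamma(\xi)}
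\]
depends only on $V$, multiplicatively. For a pair over an extension of $F$, it depends only on the induced representation. Brauer's theorem then compares it with Tate's factors. Three of the four terms are known by stability, which determines the fourth.

The geometry is done with coefficients in $\overline\F_\ell$, for all large $\ell$. The steps are distributed as follows.
\[
\begin{array}{l|l}
\text{step}&\text{section}\\ \hline
\text{unfolding}&\ref{sec:whit}\\
\text{irreducibility and injectivity}&\ref{sec:irr}\\
\text{the cross-ratio modulo }\ell&\ref{sec:kummer}\text{--}\ref{sec:comparison}\\
\text{local factors of pairs}&\ref{sec:pairs}\\
\text{surjectivity}&\ref{sec:completion}
\end{array}
\]

\section{Local factors and Hecke operators}\label{sec:prelim}
\subsection{Rankin--Selberg factors}
For a finite extension $K/F$ we use the character $\psi\circ\mathrm{Tr}_{K/F}$ and self-dual measures. A character of $F^\times$ is viewed on $K^\times$ and on $\GL_n(K)$ through the norm and the determinant. The factor $\gamma(s,\tau\times\pi)$ of \cite{JPSS} is multiplicative under parabolic induction.

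Let $\tau,\pi$ be irreducible generic representations of $\GL_n(K)$, with $\pi$ supercuspidal. Let $N$ be the upper unitriangular group, and let $W,W'$ be Whittaker functions of $\tau,\pi$ for opposite characters. If $\Phi\in C_c^\infty(K^n)$ satisfies $\Phi(0)=\widehat\Phi(0)=0$, the functional equation at $s=1$ reads
\begin{equation}\label{FE}
 \int WW'(h)\,\Phi(h^{-1}e_1)\,dh
 =\pm\gamma(1,\tau\times\pi)\int WW'(h)\,\widehat\Phi({}^te_nh)\,|\det h|\,dh .
\end{equation}
Both integrals are over $N(K)\backslash\GL_n(K)$ and are finite sums. The sign is a monomial in $\omega_\tau(-1)$ and $\omega_\pi(-1)$. The same theory holds over $\overline\F_\ell$, and gamma factors commute with reduction \cite{KM}.

If $\tau,\pi$ are generic of ranks $n',n$ and $\chi$ is a sufficiently ramified character of $F^\times$, then
\begin{equation}\label{stability}
 \gamma(s,\tau\chi\times\pi)
 =(\omega_\tau^{n}\omega_\pi^{n'})(c_\chi)^{-1}\,\gamma(s,\chi\circ\mathrm N_{K/F})^{nn'},
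\end{equation}
where $c_\chi\in F^\times$ depends only on $\chi$ and $\psi$. Indeed, \cite{JS} reduces this to principal series, and the case of characters is the Gauss-sum calculation in \cite[4.16]{De}. Both arguments are local.

\subsection{Sheaves and Fourier transforms}
Until Section~\ref{sec:pairs}, coefficients are in $\Lambda=\overline\F_\ell$, where $\ell\ne p$ and $\sqrt p\in\Lambda$ is fixed. All v-stacks are over $\mathrm{Spd}\,C$, with $C$ an algebraically closed perfectoid field over $\overline\F_p$. We use the six operations of \cite{ECD,GHW}. The symbol $\int$ denotes direct image with compact supports. For a cohomologically smooth map, $\oint$ denotes the left adjoint of pullback. Our constructions by pullback, tensor product and $\int$ give overconvergent complexes \cite[\S2]{Sc25}, so their vanishing can be tested at geometric points of rank one.

Let $X$ be the Fargues--Fontaine curve, and let $Y=Y_F$ be the space of its divisors of degree one. It is proper and smooth of dimension one. Representations of $W_F$ embed fully faithfully in $D(Y)$ \cite[II.1.21, IV.7.1]{FS}. For a $C$-point $i$ one has $i^!\Lambda\simeq\Lambda[-2]$. Hence removing finitely many such points does not change the sections of a local system, and leaves $Y$ connected.

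Write $\BC(Q)$ for the space of sections of a coherent sheaf $Q$. Call $Q$ \emph{positive} if it is the sum of a torsion sheaf and a bundle with positive slopes. Then $\BC(Q)$ is smooth and $\oint_{\BC(Q)}\Lambda=\Lambda$ \cite[II.3.5, V.2.1]{FS}. A self-extension $e$ of a line bundle is an $F$-torsor, and $\psi(e)$ denotes the associated local system of rank one. This applies in particular to a principal part $e\in\OO(D)/\OO$.

\begin{lemma}[Orthogonality and inversion; cf.\ \cite{AL2}]\label{fourier}
If $Q$ is positive and $0\ne e\in\Ext^1(Q,\OO)$, then $\int_{t\in\BC(Q)}\psi(t^*e)=0$. For a fixed bundle $Q$, the Fourier transform from the stack of extensions of $Q$ by $\OO$ to $\BC(Q)$ is an equivalence. For positive $Q$ this also holds in families.
\end{lemma}
\begin{proof}
The middle term $Q'$ of $e$ has no nonzero map to $\OO$, so it is positive. The map $\BC(Q')\to\BC(Q)$ is the $F$-torsor in question. The group $F$ acts trivially on the line $\int_{\BC(Q')}\Lambda$, since it acts through a connected group. The first assertion follows.

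For positive $Q$, this shows that the composite of the two Fourier transforms has its kernel on the diagonal, which gives inversion. For slope zero the transform is the usual one for smooth representations of $F^a$. For negative slopes, both categories are that of a point. A general bundle is a sum of these three types.
\end{proof}

\subsection{Hecke operators and parameters}
Let $\Bun$ be the stack of bundles of rank $n$. Representations of $\GL_n(F)$ are placed on the open stratum of trivial bundles and extended by zero. For $d<\ell$, put $Y^{[d]}=[Y^d/S_d]$, and define
\[
 (T^d\cG)(E_0,y)=\int_{E\supset E_0}\cS_d\otimes\cG(E)\qquad(y\in Y^{[d]}).
\]
Here $E/E_0$ has divisor $\sum y_i$, and $\cS_d$ is the Satake sheaf of $\mathrm{std}^{\boxtimes d}$. This kernel is universally locally acyclic (ULA), self-dual, and compatible with composition \cite[Ch.~VI]{FS}. Put $T=T^1$, and let $T'$ be the operator of lower modifications. At a point of $Y$, the operators $T,T'$ are adjoint on both sides, and they preserve compact objects and ULA objects \cite[IX.2.2]{FS}.

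At a geometric point $y$ of $Y^{[d]}$, Schur--Weyl duality gives
\begin{equation}\label{schur}
 T^d_y=\bigoplus_\mu\mathrm{Sp}_\mu\otimes T_\mu .
\end{equation}
Here $\mu$ assigns to each point of $y$ a partition of its multiplicity with at most $n$ parts. The $\mathrm{Sp}_\mu$ are distinct irreducible representations of the stabilizer of $y$.

We use the spectral action \cite[X.0.1]{FS} and the following local parts of \cite[I.9.6]{FS}. The parameter is given by class field theory for $n=1$. It is compatible with twists, central characters, and parabolic induction. It commutes with reduction modulo $\ell$, since excursion operators are defined integrally. In characteristic zero it is independent of $\ell$ \cite[Theorem~1.1]{Sc25}.

A character $\chi$ of $F^\times$ gives a multiplicative local system $\cL\mapsto\chi(\cL)$ on the Picard stack $\Z\times BF^\times$. We write as though $y\mapsto\chi(\OO(y))$ were the character $\chi$ of $W_F$, and $T$ the operator of the standard representation. With the opposite convention, every representation of $W_F$ below is replaced by its dual, and no conclusion changes.

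\section{Whittaker coefficients and unfolding}\label{sec:whit}
\subsection{Coefficients and the Pieri rule}
Let $\Bun'_d$ classify bundles $E$ of rank $n$ and degree $d$ with a fibrewise nonzero section $s$. A complex on $\Bun$ and its pullback to $\Bun'_d$ have the same name. The formula for $T^d$ defines a functor $D(\Bun'_d)\to D(\Bun'_0\times Y^{[d]})$. Since $\cS_d$ is ULA and self-dual, its right adjoint is
\[
 (R\cM)(E,s)=\int_{y}\int_{s\in E_0\subset E}\cS_d\otimes\cM(E_0,s,y).
\]
Write $U_\mu$ for the right adjoint of $T_\mu$. Write $T_{y,i}$ and $U_{y,i}$ for the operators of $\bigwedge^i\mathrm{std}$ at a point $y$.

Over a geometric point, take effective divisors $Z_1\le\dots\le Z_k$, where $1\le k\le n$, and a bundle $Q$ of rank $n-k$. Consider the stack of bundles $E$ filtered with graded pieces $\OO(Z_1),\dots,\OO(Z_k),Q$. It maps to $\Bun'$ by $\OO\to\OO(Z_1)\subset E$. For $j<k$, pulling back along $\OO(Z_j)\to\OO(Z_{j+1})$ gives a self-extension $e_j$ of $\OO(Z_j)$. Put
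\[
 c_{Z,Q}(\cG)=\int\psi(e_1+\dots+e_{k-1})\otimes\cG .
\]
We call $\cG$ \emph{nondegenerate} if all coefficients with $k<n$ vanish, over all geometric points. For $k=n$ we write $c_Z$ and shift by $\sum_j(2j-n-1)\deg Z_j$. Such a $Z$ assigns a partition with at most $n$ parts to each point.

\begin{lemma}[Vanishing criterion]\label{conservative}
If all coefficients of $\cG$ with first divisor $Z_1$ vanish, then $\cG$ vanishes wherever $s$ has divisor $Z_1$.
\end{lemma}
\begin{proof}
Such points lie on the stack of extensions of some $Q$ by $\OO(Z_1)$. By Lemma~\ref{fourier}, it suffices that the Fourier transform vanish at every $t:\OO(Z_1)\to Q$. At $t=0$ it is a coefficient with $k=1$. A nonzero $t$ has saturation $\OO(Z_2)$ with $Z_2\ge Z_1$. Repeat the argument for the transform, viewed on the stack of pairs $(Q,t)$.
\end{proof}

\begin{lemma}[Pieri rule]\label{pieri}
The complex $c_Z(T_{y,i}\cG)$ has a finite filtration with quotients $c_{Z^+}(\cG)$. Here $Z^+$ runs over the increasing sequences obtained by adding $y$ to exactly $i$ of the $Z_j$. The same holds for $U_{y,i}$, with $y$ subtracted and the divisors remaining effective. Both $T_{y,1}$ and $U_{y,1}$ preserve nondegeneracy.
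\end{lemma}
\begin{proof}
Stratify the modifications $E\subset E^+$ by the set $I$ of graded pieces that grow. A stratum maps to the stack of filtered bundles $E^+$ of type $Z^+$. Its fibres are Schubert cells, of dimension $a=\#\{j<j':j\in I,\ j'\notin I\}$.

If $Z^+$ is increasing, the torsors $e_j$ for $E$ and $E^+$ agree. The stratum then contributes $c_{Z^+}(\cG)$, because $i(n-i)-2a=\sum_{j\in I}(2j-n-1)$. Otherwise there is $j\in I$ with $j+1\notin I$ such that $Z_j,Z_{j+1}$ have equal multiplicity at $y$. The $(j,j+1)$ coordinate of the cell translates $e_j$ through $\OO(y)/\OO$. The contribution vanishes by Lemma~\ref{fourier}.

For $U_{y,i}$, exchange the roles of the two bundles. The condition $s\in E_0$ says that the first divisor remains effective. For $k<n$ and $i=1$ there is one more stratum, on which $Q$ is modified. It maps to the stack of the modified filtered bundles with affine fibres, and the character descends. Its contribution is thus an integral of coefficients $c_{Z,Q'}(\cG)$, which vanish for nondegenerate $\cG$.
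\end{proof}

In degree zero the only coefficient with $k=n$ is $c_0$, the twisted $N(F)$-coinvariants at the trivial bundle. Write $\bar c_0$ for the coefficient with $\psi$ inverted. The locus of trivial bundles in $\Bun'_0$ is $BP(F)$, where $P$ is the stabilizer of $e_1$. For complexes supported there, the coefficients are the Bernstein--Zelevinsky derivatives. Let $\cW$ be the compactly induced Gelfand--Graev representation of $P(F)$, extended by zero. By \cite[\S3]{BZ}, it is nondegenerate, the functor $\cW\boxtimes(-)$ is fully faithful, and there is a natural map
\begin{equation}\label{kirillov}
 \cW\boxtimes c_0\cM\longrightarrow\cM
\end{equation}
inducing an isomorphism on $c_0$. If $\cM$ is nondegenerate, Lemma~\ref{conservative} shows that \eqref{kirillov} is an isomorphism. In that case, for every $\cM'$ and every character $\nu$,
\begin{equation}\label{degree0}
 \int_{\Bun'_0}\cM'\otimes\cM\otimes\nu(\det)=\bar c_0\cM'\otimes c_0\cM .
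\end{equation}
For representations, this isomorphism is the Rankin--Selberg integral. Its right side does not involve $\nu$.

\subsection{Unfolding in positive degree}
\begin{proposition}[Hecke inversion]\label{inversion}
If $\cG\in D(\Bun'_d)$ is nondegenerate, the unit $\cG\to RT^d\cG$ is an isomorphism. For $d=1$, the counit $c_0TR\cM\to c_0\cM$ is an isomorphism for every $\cM$.
\end{proposition}
\begin{proof}
By Lemma~\ref{pieri}, the functor $c_0T_\mu U_{\mu'}$ kills every complex killed by $c_0$. By \eqref{kirillov}, it is therefore determined by its value on $\cW$. For products of the operators in Lemma~\ref{pieri}, this value is concentrated in degree zero. Its dimension is the inner product of the corresponding characters, by the classical Pieri rule. Taking summands and linear combinations, we see that $c_0T_\mu U_{\mu'}\cW$ is a line if $\mu=\mu'$ and is zero otherwise.

The counit $c_0T_\mu U_\mu\to c_0$ is thus either zero or an isomorphism. It is split surjective on $T_\mu U_\mu\cW$, by the triangle identity. Hence it is an isomorphism.

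It follows that only the point $y$ contributes to the integral over $Y^{[d]}$ in $c_0T^d_yR\cM$. This proves the assertion for $d=1$. For $\cM=T^d\cG$, take invariants under the stabilizer of $y$ in \eqref{schur}. We obtain
\[
 c_0T_y^dRT^d\cG=\bigoplus_\mu\mathrm{Sp}_\mu\otimes c_0T_\mu U_\mu T_\mu\cG
 \xrightarrow{\ \sim\ }c_0T^d_y\cG .
\]
The cone of the unit is therefore killed by $c_0T^d$. It is nondegenerate by Lemma~\ref{pieri}. The Pieri rule is unitriangular for the dominance order, so every $c_Z$ kills the cone. Apply Lemma~\ref{conservative}.
\end{proof}

\begin{corollary}[Unfolding]\label{unfolding}
If $\cG$ is nondegenerate and $\cG'$ is arbitrary, then
\[
 \int_{\Bun'_d}\cG'\otimes\cG\otimes\nu(\det)
 =\int_{Y^{[d]}}\nu^{\boxtimes d}\otimes\int_{\Bun'_0}T^d\cG'\otimes T^d\cG .
\]
\end{corollary}
\begin{proof}
Replace $\cG$ by $RT^d\cG$ and use the projection formula. We have $\nu(\det E)=\nu(\det E_0)\otimes\nu^{\boxtimes d}$, and \eqref{degree0} removes the first factor.
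\end{proof}

\section{Irreducibility and Hecke eigensheaves}\label{sec:irr}
Assume in this section that $\ell>2n^2$ and $\ell\nmid|\GL_n(\F_q)|$. Supercuspidal representations then split off from other representations. They are semisimple if the centre acts by a character \cite{Vi}.

\subsection{Degree one}
\begin{lemma}[Splitting]\label{splitting}
Let $\phi:\cG\to\cN$ be a morphism on $\Bun'_1$. Suppose $\cG$ is supported on stable bundles and $\cN$ is nondegenerate. If $c_0T(\phi)$ has a section in $D(Y)$, then $\phi$ has a section.
\end{lemma}
\begin{proof}
Use induction on $n$. For $n=1$, the functor $c_0T$ is the identity. Let $n>1$. Both complexes vanish where $s$ has a zero: for $\cG$ by stability, and for $\cN$ by Lemma~\ref{conservative}. We may therefore form their Fourier transforms on the stack of pairs $(Q,t)$, with $Q=E/\OO$. Let $j$ be the inclusion of the locus $t\ne0$.

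A quotient bundle of $\OO(1/n)$ of degree one is stable. Hence $j^*\Four\cG$ is supported on stable bundles. Also $j^*\Four\cN$ is nondegenerate, and $\Four\cN=j_!j^*\Four\cN$. Up to an invertible twist, both $c_0T$ and $c_0Tj^*\Four$ are the family of coefficients $c_{(0,\dots,0,y)}$.

By induction, $j^*\Four\phi$ has a section. In particular $\Four\cN$, and hence $\cN$, is supported over stable $Q$. The composite
\[
 \Four\cN=j_!j^*\Four\cN\to j_!j^*\Four\cG\to\Four\cG
\]
is a section of $\Four\phi$. Apply Fourier inversion over the stack of stable $Q$.
\end{proof}

\begin{theorem}[Irreducibility and injectivity]\label{irreducible}
If $\pi$ is an irreducible supercuspidal $\Lambda$-representation of $\GL_n(F)$, then $\varphi_\pi$ is irreducible and determines $\pi$.
\end{theorem}
\begin{proof}
We first show, following Boyer \cite{Bo}, that $T'\pi$ is supported on the stable bundle. The other possibilities are $E=\OO(1/k)\oplus\OO^{n-k}$ with $k<n$. The space of modifications $\OO^n\to E$ fibres over a Grassmannian of $F^n$, by the kernel of $\OO^n\to\OO^{n-k}$. The unipotent radical acts on a fibre through the connected group $\mathrm{Hom}(\OO^{n-k},\OO(1/k))$. The cohomology is therefore parabolically induced, and $\pi$ does not occur.

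Thus $T'\pi$ is a bounded complex of finite-dimensional representations of $D^\times=\mathrm{Aut}\,\OO(1/n)$. It is nonzero, since $\pi$ is a summand of $TT'\pi$. The centre acts by a character, and $D^\times$ has cohomological dimension one. Hence $T'\pi$ is a sum of shifts of irreducible representations. Let $\rho$ be one of them.

The complex $T\rho$ is supported on the trivial bundle. By adjunction it has a nonzero summand $\cM$ all of whose constituents are $\pi$. The projection onto $\cM$ gives $\phi:\rho\to R\cM$ on $\Bun'_1$. The target is nondegenerate, and $c_0T(\phi)$ has a section by Proposition~\ref{inversion}. So $\phi$ has a section. Since $\BC(\OO(1/n))\smallsetminus0$ is connected, $\rho$ has only scalar endomorphisms on $\Bun'_1$. Therefore $\phi$ is an isomorphism. In particular $\rho$ is nondegenerate and $T\rho=\cM$.

Put $\sigma=c_0T\rho$. For unramified $\chi$, Proposition~\ref{inversion} gives
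\[
 \RHom_{W_F}(\sigma,\sigma\chi)=\RHom_{\Bun'_1}(\rho,\rho\chi).
\]
So there are no maps of negative degree, and every nonzero map of degree zero is invertible. In particular $\sigma$ is indecomposable. If $\sigma_1,\sigma_2$ are irreducible and $\Ext^*(\sigma_1,\sigma_2)\ne0$, then $\sigma_1^\vee\otimes\sigma_2$ has inertia invariants. Hence all constituents of $\sigma$ are unramified twists of one another. Map an irreducible quotient of the top cohomology of $\sigma$ into the bottom cohomology of a suitable $\sigma\chi$. The resulting map must be invertible. Thus, up to shift, $\sigma$ is irreducible and $T\rho=\pi\boxtimes\sigma$.

The trace of $\varphi_\rho(w)$ is the composite $\rho\to T'T\rho\xrightarrow{w}T'T\rho\to\rho$, where $w$ acts on $\sigma$. It is therefore a matrix coefficient of $\sigma$. Since $\ell>n$, the representation $\varphi_\pi=\varphi_\rho$ is a multiple of $\sigma$. Now $\sigma$ determines $\rho=R(\cW\boxtimes\sigma)$, and $\rho$ determines $\pi$. This proves injectivity. It also shows that $\rho$ is the only constituent of $T'\pi$, so $T'\pi=\rho\boxtimes\sigma^\vee$ by adjunction.

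The two adjunctions between $T$ and $T'$ give two invariant pairings of $\sigma$ with $\sigma^\vee$. They differ by a scalar $b$. The composites $\pi\to TT'\pi\to\pi$ and $\rho\to T'T\rho\to\rho$ are then $\pm b\dim\sigma$ and $\pm b^{-1}\dim\sigma$. Both equal $\dim\mathrm{std}=n$. Hence $n^2\equiv\pm(\dim\sigma)^2\pmod\ell$. As $\dim\sigma\le n$ and $\ell>2n^2$, we get $\dim\sigma=n$.
\end{proof}

\subsection{Eigensheaves}
Call $\tau$ \emph{separated} if it is induced from irreducible supercuspidals $\tau_1,\dots,\tau_k$ whose parameters have pairwise no common constituent on wild inertia. Such a representation is irreducible and generic \cite{Zel,Vi}.

\begin{proposition}[Existence of eigensheaves]\label{eigen}
For separated $\tau$, there is a Hecke eigensheaf $A_\tau$ with eigenvalue $\varphi_\tau$ whose stalk at the trivial bundle has $\tau$ as a direct summand. If $\tau$ is supercuspidal, all proper constant terms of $A_\tau$ vanish.
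\end{proposition}
\begin{proof}
By Theorem~\ref{irreducible} and the hypothesis on $\ell$, the component of the stack of parameters containing $\varphi_\tau$ is $(\mathbf G_m\times B\mathbf G_m)^k$; see \cite[X.2]{FS}. Let $A_\tau$ be obtained by letting the direct image of $\Lambda$ under the point $\varphi_\tau$ act on $\tau$. The projection formula gives $T^dA_\tau=A_\tau\boxtimes\varphi_\tau^{\boxtimes d}$, equivariantly for $S_d$, and likewise for $T'$.

The summand of weight zero for $\mathbf G_m^k$ is the Koszul complex of $\tau$ for $k$ functions that vanish on $\tau$. It lies in degrees $\le0$, and the natural map from $\tau$ is an isomorphism on $H^0$. So $\tau$ splits off.

Let $k=1$, and let $\CT$ be integration over extensions of $E_2$ by $E_1$. A modification of an extension modifies either $E_1$ or $E_2$. Thus $\CT(A_\tau)\boxtimes\varphi_\tau$ is an extension of twists of $T_1\CT(A_\tau)$ and $T_2\CT(A_\tau)$, where $T_i$ acts on $E_i$. Apply $R\Gamma(Y,\varphi_\tau^\vee\otimes-)$. On the two pieces this is the spectral action of a perfect complex with fibres $R\Gamma(W_F,\varphi_\tau^\vee\otimes V)$, where $\dim V<n$. These fibres vanish. Since $R\Gamma(W_F,\varphi_\tau^\vee\otimes\varphi_\tau)\ne0$, we obtain $\CT(A_\tau)=0$.
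\end{proof}

A complex with vanishing constant terms is supported on semistable bundles, because the Harder--Narasimhan filtration splits. Its pullback to every $\Bun'_d$ is nondegenerate. The same is true after dualizing the bundle or tensoring it with a line bundle.

\section{Kummer sheaves and determinants of cohomology}\label{sec:kummer}
\subsection{A family joining two characters}
Fix an integer $m$, a faithful character $\eta:\mu_m\to\Lambda^\times$, and $g\in W_F$ acting trivially on $\mu_m$. Put
\begin{equation}\label{kappa}
 \kappa(a)=\eta\bigl(g(a^{1/m})/a^{1/m}\bigr)\qquad(a\in F^\times),
\end{equation}
and assume $\kappa\ne1$. Fix a character $\xi$ of finite order with $\xi(g)=1$. From now on $\nu$ denotes $1$ or $\xi$. Let $F_1/F$ be a finite Galois extension that splits $\xi$ and contains the group $\widetilde F=\{w:w^m\in F^\times\}$.

A point of $Y_{F_1}$ is a divisor $z$ of degree one on $X$ with an $F$-embedding $F_1\to\OO_z$. Choose a $C$-point $s_0$ of $Y_{F_1}$, put $s_1=gs_0$, and let $x\in Y$ be their common image. Let $S$ be the complement in $Y_{F_1}$ of the other points above $x$, and put $S^\circ=S\smallsetminus\{s_0,s_1\}$. Then $S^\circ$ is connected.

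Over $S$ we have the tautological point $x_1$ and the constant point $x_2=s_0$. Put $D=x_1+x_2$. The two divisors are disjoint over $S^\circ$, and $D=2x$ at $s_0$ and $s_1$. Choose a basis of $\xi_x$. Since $\xi(g)=1$, there is a trivialization of $x_1^*\xi$ that agrees with this basis at \emph{both} $s_0$ and $s_1$. We use these trivializations throughout.

Let $\cL$ be a line bundle and $z$ a point of $Y_{F_1}$. The bundle $\OO(d)$ descends from a trivial bundle, with a power of a fixed uniformizer as descent datum. The isomorphisms $\cL\simeq\OO(d)$ therefore distinguish an $F^\times$-torsor of bases of $\cL|_z$. For any basis $t$ of $\cL|_z$, the elements $w\in\OO_z^\times$ for which $w^mt$ is distinguished form an $\widetilde F$-torsor. Extend $\eta$ to a smooth character $\widetilde\eta$ of $\widetilde F$, and let $L_z(\cL,t)$ be the associated local system. For a basis $t$ of $\cL|_D$, put
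\[
 L(\cL,t)=L_{x_1}(\cL,t)\otimes L_{x_2}(\cL,t)^{-1}.
\]
This is multiplicative in $(\cL,t)$.

At $s_i$ the two torsors have the same underlying space, and the actions of $\widetilde F$ differ by $g^i$. Moreover $\widetilde\eta(gw)/\widetilde\eta(w)=\kappa(w^m)$. After inverting $L$ if necessary, we therefore have
\begin{equation}\label{ends}
 L(\cL,t)=\kappa^i(\cL)\quad\text{at }s_i,\text{ independently of }t.
\end{equation}
We also write $L$ for the sheaf $y\mapsto L(\OO(y),1)$ on $(Y\times S)\smallsetminus D$, extended by zero.

\begin{lemma}[Local acyclicity and cleanness]\label{clean}
On $Y\times S^\circ$, the sheaf $L$ is ULA over $S^\circ$, and its Verdier dual is again extended by zero across $D$. For a finite-dimensional representation $V$ of $W_F$,
\[
 \int_YV\otimes L=H(V)[-1]
\]
for a local system $H(V)$ of finite rank on $S^\circ$.
\end{lemma}
\begin{proof}
It suffices to treat the factor $L_z$, for $z=x_1$ or $x_2$. Let $\mathcal P$ classify line bundles $\cL$ of degree one generated by two sections $t,t'$, with $t'(z)\ne0$. The divisor of $t$ gives a smooth surjection $\mathcal P\to Y\times S^\circ$.

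Consider the map $a=t(z)/t'(z)$ from $\mathcal P$ to the affine line over $\OO_z$. Let $E_a\subset\OO^2$ be the modification at $z$ defined by $a$; it has degree $-1$. Over the affine line, $\mathcal P$ is open in the space of line subbundles $\cL^{-1}\subset E_a$. The normal bundle has degree one. Hence $a$ is smooth, by the Jacobian criterion \cite[IV.4.2]{FS}.

Up to a local system, the pullback of $L_z$ to $\mathcal P$ is the pullback by $a$ of a nontrivial Kummer sheaf extended by zero. That sheaf is a summand of the direct image of $\Lambda$ under $w\mapsto w^m$. So it is ULA, and its dual has the same form. This proves the first assertion.

By properness, $\int_YV\otimes L$ is locally constant and perfect \cite[IV.2]{FS}. Its $H^0$ vanishes, because a section is zero near $D$ and the complement of $D$ is connected. Degrees at least two vanish by duality.
\end{proof}

\subsection{Linked classes}
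Fix a finite set $\mathfrak V$ of irreducible representations of $W_F$ with $R\Gamma(W_F,V\nu)=0$ for all $V\in\mathfrak V$ and both $\nu$. An \emph{elementary} complex on $Y^d$ is an external product of complexes $\delta_x$ and $V[1]$, where $\delta_x$ is the skyscraper at $x$ and $V\in\mathfrak V$. Let $\mathrm{pr}:Y^d\to Y^{[d]}$ be the projection. Let $\cT_d$ be the thick subcategory of $D(Y^{[d]})$ generated by the objects $Z\otimes\mathrm{pr}_*\mathcal E$, with $\mathcal E$ elementary and $Z$ any complex of vector spaces.

Suppose that the restriction of $\cK$ to each stratum $x^a\times(Y\smallsetminus x)^b$ has the form $Z_a\otimes V^{\boxtimes b}$, where $V$ has constituents in $\mathfrak V$. Then $\cK\in\cT_d$. This follows by excision, since $\cK$ is a summand of $\mathrm{pr}_*\mathrm{pr}^*\cK$.

Put
\[
 h_\nu(\cK)=\int_{Y^{[d]}}\cK\otimes\nu^{\boxtimes d},
\]
and use the same notation in families over $S$. Let $\delta^{[d]}$ be the constant sheaf on $[x^d/S_d]$, so that $h_\nu(\delta^{[d]})=\Lambda$. Call a morphism an \emph{equivalence} if $h_1$ and $h_\xi$ both make it invertible. Say that
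\[
 (a,b)\in H^0h_1(\cK)\times H^0h_\xi(\cK)
\]
is \emph{linked} if it is the image of $(1,1)$ under a morphism $\delta^{[d]}\to\cK$ in the localization of $\cT_d$ at the equivalences. Linked pairs form a vector space. They are preserved by morphisms and by inverses of equivalences. They are also preserved by the convolution $*$, which is external product followed by direct image along $Y^{[a]}\times Y^{[b]}\to Y^{[a+b]}$.

We shall use the following formula. If $\mathcal E,\mathcal E'$ are complexes on $Y^d$ over a base, $\mathcal E'$ is ULA, and $Z,Z'$ come from the base, then Verdier duality gives
\begin{equation}\label{hom}
 \RHom(Z\otimes\mathcal E,Z'\otimes\mathcal E')
 =\RHom\Bigl(Z\otimes\int_{Y^d}\mathcal E\otimes\mathbb D\mathcal E',\ Z'\Bigr).
\end{equation}

\begin{lemma}[Rigidity]\label{rigid}
If $(a,b)$ is linked, then $a=0$ if and only if $b=0$. In particular, $a$ determines $b$.
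\end{lemma}
\begin{proof}
It suffices to prove that, for a morphism $v$ of $\cT_d$, the vanishing of $H^0h_\nu(v)$ does not depend on $\nu$.

The complexes $\RHom(\delta_x,V[1])$ and $\RHom(V[1],\delta_x)$ lie in degree one. By K\"unneth, there are no maps of negative degree between the objects $\mathrm{pr}_*\mathcal E$. There are no maps of degree zero between nonisomorphic ones. Their endomorphism algebras are group algebras of subgroups of $S_d$, hence semisimple. The triangulated category $\cT_d^f$ generated by their indecomposable summands therefore has a bounded $t$-structure whose simple objects are these summands \cite[1.3.13--14]{BBD}.

For either $\nu$, the functor $h_\nu$ sends $\delta^{[d]}$ to $\Lambda$ and kills every other simple object. It is thus $t$-exact. By \eqref{hom}, $\cT_d$ is a full subcategory of $\Ind(\cT_d^f)$, and $h_\nu$ commutes with filtered colimits. So $H^0h_\nu(v)=0$ exactly when the image of $H^0(v)$ in the heart has no subquotient $\delta^{[d]}$. This condition does not involve $\nu$.
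\end{proof}

\subsection{The determinant near a collision}
Suppose that the constituents of $V$ and $V\kappa$ lie in $\mathfrak V$, and that $H(V)$ and $H(V\xi)$ have the same rank $r$. Put
\[
 \lambda(V)=\det H(V\xi)\otimes\det H(V)^{-1},\qquad
 \mathcal D_V=(V\otimes L)^{\boxtimes r}\otimes\det H(V)^{-1}[r].
\]
The second is a complex on $Y^{[r]}\times S^\circ$. By K\"unneth, $h_1(\mathcal D_V)=\Lambda$ and $h_\xi(\mathcal D_V)=\lambda(V)$.

Let $j:S^\circ\to S$ be the inclusion, and let $\Psi_i(V)$ be the restriction of $Rj_*\mathcal D_V$ to the fibre at $s_i$. Where $b$ of the coordinates avoid $D$, they contribute only a local system that extends across $s_i$. Smooth base change and \eqref{ends} show that the restriction of $\Psi_i(V)$ to a stratum has the form $Z_a\otimes(V\kappa^i)^{\boxtimes b}$. Thus $\Psi_i(V)\in\cT_r$. By proper base change, $H^0h_\xi\Psi_i(V)$ is the space of germs of sections of $\lambda(V)$ on punctured neighbourhoods of $s_i$.

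Call such a germ $e$ \emph{distinguished at $s_i$} if $(1,e)$ is linked in $\delta^{[a]}*\Psi_i(V)$ for some $a$ with $a+r<\ell$.

\begin{lemma}[Distinguished germs]\label{distinguished}
There is at most one distinguished germ at $s_i$, and it is nonzero. If $e,e'$ are distinguished for $V,V'$, then $e\otimes e'$ is distinguished for $V\oplus V'$, provided the total degree stays below $\ell$.
\end{lemma}
\begin{proof}
Two values of $a$ can be made equal by convolution with some $\delta^{[a']}$. The first assertion then follows from Lemma~\ref{rigid}. The natural map $\mathcal D_V*\mathcal D_{V'}\to\mathcal D_{V\oplus V'}$ induces the exterior product on cohomology, up to a nonzero constant independent of $\nu$. It gives a map $\Psi_i(V)*\Psi_i(V')\to\Psi_i(V\oplus V')$, which proves the second assertion.
\end{proof}

\section{Construction of test sheaves}\label{sec:test}
Let $K/F$ be finite. We now work on the curve of $K$ and write $D$ also for the pullback of $D$, which has degree $2[K:F]$. The sheaves $L$ and $\nu$ are evaluated on line bundles through the norm. Let $\BB^+$ be the completion along $D$, let $f$ be a local equation of $D$, and put $\BB=\BB^+[1/f]$.

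\subsection{Howe vectors}
Let $J\subset\GL_n(\BB)$ be defined by
\[
 u_{ij}\in f^{i-j}\BB^+\quad(i<j),\qquad
 u_{ij}-\delta_{ij}\in f^{i-j+1}\BB^+\quad(i\ge j).
\]
It is conjugate, by $\mathrm{diag}(f^i)$, to the inverse image of $N(\BB^+/f)$. Hence $\psi(u)=\psi(\sum u_{i,i+1})$ is multiplicative on $J$, as it is on $N(\BB)$. It is trivial on $J_0=J\cap\GL_n(\BB^+)$, and $J/J_0=(N\cap J)/N(\BB^+)$. The congruence subgroup of level $f^{2n}$ fixes every lattice $u(\BB^+)^n$ with $u\in J$.

\begin{lemma}[Support of a Howe vector]\label{howe}
Let $\sW$ be a complex on $P(\BB)/P(\BB^+)$ that is equivariant for $(N(\BB),\psi)$. For $k\in P(\BB^+/f^{2n})$, put
\[
 \sW^\sharp(k)=\int_{u\in J/J_0}\psi(u)^{-1}\otimes\sW(ku).
\]
Then $\sW^\sharp$ is supported on $P\cap J_0$. Restriction to $u=1$, followed by the trace, gives an isomorphism $\oint_k\sW^\sharp(k)\to\sW(1)$.
\end{lemma}
\begin{proof}
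Raising the level $f^{2n}$ changes nothing. We use induction on $n$, the case $n=1$ being trivial. Let $\sW_1$ be obtained by integrating only over the first row $v$ of $u$. Restriction to $u=1$ factors as $\sW^\sharp\to\sW_1\to\sW$, and these maps are equivariant under right translation by $P\cap J_0$.

For an element of $P$, let $h\in\GL_{n-1}$ be its lower block, and put $b=h^{-1}e_2-e_2$. By equivariance, the integrand of $\sW_1$ transforms in $v$ by $\psi(vb)$. Lemma~\ref{fourier} shows that $\sW_1$ vanishes unless
\[
 b\in\Xi:=\bigoplus_{j\ge2}f^{j-1}\BB^+e_j .
\]
This condition is stable under right translation by the remaining rows of $N\cap J$. So $\sW^\sharp$ and $\sW_1$ are both supported on the locus $P_1\subset P(\BB^+)$ where it holds. Moreover $P_1=P'(\BB^+)(P\cap J_0)$, where $P'\subset\GL_{n-1}$ is the stabilizer of $e_2$.

On $P'(\BB)$, the complex $\sW_1$ is $\sW$ tensored with a line. Apply the induction hypothesis to it. The group $P\cap J_0$ is an iterated extension of spaces with trivial homology. We obtain the support assertion and an isomorphism $\oint\sW^\sharp\to\oint\sW_1$.

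It remains to treat $\oint\sW_1\to\sW(1)$. The map $b:P(\BB^+/f^{2n})\to(\BB^+)^{n-1}/\Xi$ is smooth. The morphism $\sW_1\to\sW$ is $\sW(1)$ tensored with the pullback of
\[
 \int_v\psi(vb)\longrightarrow\Lambda .
\]
The source is a line supported at $b=0$. The fibre of this morphism is $\int_{v\ne0}\psi(vb)$, whose integral over $b$ vanishes. So the morphism is the Gysin map, up to a unit. Consequently $\oint\sW_1\to\sW(1)$ is the trace map $\oint_{P_1}\sW(1)\to\sW(1)$. This is the trace map that occurs in the induction hypothesis for $P'$.

Precisely, then, the induction hypothesis says that the composite of $\oint\sW^\sharp\to\oint\sW_1$ with this trace map is an isomorphism; only the composite is asserted to be one, and only the composite is used. That composite is the map of the lemma.
\end{proof}

\subsection{The twisted test sheaf}
Let $A$ be a complex on $\Bun$, and put $A^\dagger(E)=A(E^\vee)$. On the stack over $S$ of pairs $(E,v)$, with $v\in E/f^{2n}E$, define
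\[
 \cF(E,v)=\oint_{k}L(\det k)^{-1}\otimes\int_{u\in J/J_0}\psi(u)^{-1}\otimes A^\dagger(Eku).
\]
Here $k$ runs over bases of $E/f^{2n}E$ with first vector $v$. The bundle $Eku$ is obtained from $E$ by replacing its lattice along $D$ with $ku(\BB^+)^n$. Clearly $\cF(E,0)=0$. We pull $\cF$ back to $\Bun'\times S$ by reducing sections modulo $f^{2n}$.

\begin{proposition}[The first coefficient]\label{test}
With the appropriate sign of $\psi$ on $J$, there is an isomorphism $\bar c_0\cF\simeq\bar c_0A^\dagger$ over all of $S$. At $s_i$ it is induced by a morphism
\[
 \cF(E,v)\longrightarrow A^\dagger(E)\otimes\kappa^i(\det E^\vee).
\]
\end{proposition}
\begin{proof}
For $h\in P(\BB)$, put $\sW(h)=\oint\psi(\sum e_j)^{-1}\otimes A^\dagger(Eh)$. The integral is over $N$-bundles $E$ trivialized along $D$ to sufficiently high order, and it does not depend on that order. Regluing by $u\in N(\BB)$ translates $e_j$ by the principal part of $u_{j,j+1}$. So $\sW$ is equivariant; this fixes the sign.

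Interchanging the integrals gives $\bar c_0\cF=\oint_kL(\det k)^{-1}\otimes\sW^\sharp(k)$. On $P\cap J_0$ we have $\det k\equiv1\pmod f$, so $L(\det k)$ is trivial there. Lemma~\ref{howe} identifies the integral with $\sW(1)=\bar c_0A^\dagger$.

At $s_i$, the sheaf $L(\det k)^{-1}$ is $\kappa^i(\det E^\vee)$ for all $k$, by \eqref{ends}. Restriction to $u=1$ and the trace over $k$ then define the required morphism.
\end{proof}

\section{Comparison of gamma factors modulo $\ell$}\label{sec:comparison}
A \emph{datum} is a triple $\mathbf a=(K,\tau,\pi)$, where $K/F$ is finite and $\tau,\pi$ are representations of the same $\GL_n(K)$, with $\tau$ separated and $\pi$ irreducible supercuspidal. Put
\[
 V(\mathbf a)=\Ind_{W_K}^{W_F}(\varphi_\tau\otimes\varphi_\pi),\qquad
 \gamma_{\mathbf a}(\chi)=\gamma(1,\tau\chi\times\pi),\qquad
 \cross(\mathbf a)=\frac{\gamma_{\mathbf a}(1)\gamma_{\mathbf a}(\kappa\xi)}{\gamma_{\mathbf a}(\kappa)\gamma_{\mathbf a}(\xi)} .
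\]
Call $\mathbf a$ \emph{regular} if none of the four representations $V(\mathbf a)\kappa^i\nu$ has a constituent $1$ or $|\cdot|^{\pm1}$. Their constituents then have no Galois cohomology.

\begin{theorem}[Cross-ratios]\label{cross}
Let $(\mathbf a_j)$ and $(\mathbf b_j)$ be finite lists of regular data with $\bigoplus V(\mathbf a_j)\simeq\bigoplus V(\mathbf b_j)$. If $\ell$ exceeds a bound depending only on their fields and ranks, then
\[
 \prod_j\cross(\mathbf a_j)=\prod_j\cross(\mathbf b_j).
\]
\end{theorem}

Let $\mathfrak V$ consist of the constituents of the representations $V(\mathbf a_j)\kappa^i$. Until the last subsection we treat one datum $\mathbf a$, and write $V=V(\mathbf a)$, $A=A_\tau$, and $B=A_\pi$.

\subsection{Unfolding and Poisson summation}
Put $D'=2nD$ and $M=n\deg D'$. For a bundle $G$ and $v^*\in G(D')/G$, put
\[
 \widehat\cF(G,v^*)=\int_v\cF(G^\vee,v)\otimes\psi(\langle v,v^*\rangle).
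\]
View $\Bun'_d\times S$ as the stack of bundles $G$ of degree $d-M$ with a nonzero section of $G(D')$. Then $\widehat\cF$ and $B(G)$ are complexes on it. Let $\cK_d$ be the direct image to $Y^{[d]}\times S$ of the complex
\[
 \int_{\Bun'_0}T^d\widehat\cF\otimes T^dB\qquad\text{on }Y_K^{[d]}\times S.
\]

Modifications away from $D$ commute with every step in the definition of $\widehat\cF$. Since $L$ is multiplicative, $\widehat\cF$ is an eigensheaf away from $D$, with eigenvalue $\varphi_\tau\otimes L$. Using $T^{a+b}=T^aT^b$, we obtain
\begin{equation}\label{factor}
 \cK_{a+b}=\cK_a\boxtimes(V\otimes L)^{\boxtimes b}\qquad\text{on }Y^{[a]}\times(Y\smallsetminus D)^{[b]},
\end{equation}
over all of $S$. In particular, the fibre $\cK_{d,s_i}$ lies in $\cT_d$. Corollary~\ref{unfolding} and the trivialization of $\nu(\OO(D'))$ give
\begin{equation}\label{period}
 h_\nu(\cK_d)=\int_{\Bun'_d}\widehat\cF\otimes B\otimes\nu(\det G).
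\end{equation}

\begin{lemma}[The zero section]\label{zero}
The integral \eqref{period} is unchanged if the zero section is included. Moreover $\int A\otimes B\otimes(\kappa^i\nu|\cdot|^{t})(\det)=0$ on each component of $\Bun$, for $t=0,\pm1$.
\end{lemma}
\begin{proof}
Work at a geometric point of $S$. Let $I_d$ be the integral over the zero section in degree $d$. Moving a Hecke operator from $\widehat\cF(\cdot,0)\otimes\nu$ to $B$ gives
\[
 I_d\otimes\varphi_\tau\otimes L\otimes\nu\simeq I_{d+1}\otimes\varphi_\pi^\vee
 \qquad\text{on }Y_K\smallsetminus D .
\]
If $I_d\ne0$, then $V\nu\otimes L$ has a nonzero section on $Y\smallsetminus D$. Over $S^\circ$ this contradicts Lemma~\ref{clean}. At $s_i$ it contradicts regularity. The second assertion is proved in the same way.
\end{proof}

Put $Z=\bar c_0A\otimes c_0B$ and $Z^\dagger=\bar c_0A^\dagger\otimes c_0B^\dagger$. The summands $\tau$ and $\pi$ give one-dimensional direct summands $\Lambda z\subset Z$ and $\Lambda z^\dagger\subset Z^\dagger$. We suppress below an invertible complex on $S$ that is independent of $\nu$, by absorbing it into $\cK_d$.

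\begin{lemma}[Poisson summation]\label{poisson}
Over $S$, one has $h_\nu(\cK_{M+1})=0$ and $h_\nu(\cK_M)\simeq Z^\dagger$.
\end{lemma}
\begin{proof}
Because of the factor $B$, we may assume that $G$ is semistable of degree one or zero. Then $G(D')$ is positive. An element $v\in G^\vee/f^{2n}G^\vee$ defines a class in $\Ext^1(G(D'),\OO)$, which vanishes exactly when $v\in H^0(G^\vee)$. Lemma~\ref{fourier} therefore gives
\begin{equation}\label{PS}
 \int_{\BC(G(D'))}\widehat\cF=\Bigl(\int_{\BC(G^\vee)}\cF\Bigr)\otimes\int_{\BC(G(D'))}\Lambda .
\end{equation}
In degree one, $H^0(G^\vee)=0$ and the right side vanishes. In degree zero, integrate against $B\otimes\nu(\det G)$. The last factor of \eqref{PS} is invertible, and $N(K)$ acts trivially on it. Since $\cF$ vanishes at $v=0$, equation~\eqref{degree0} for the bundle $G^\vee$ gives $\bar c_0\cF\otimes c_0B^\dagger$. Apply Proposition~\ref{test}.
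\end{proof}

\subsection{The two special fibres}
\begin{proposition}[Recovery of the gamma factor]\label{special}
The values $\gamma_{\mathbf a}(\kappa^i\nu)$ are finite and nonzero. There is a sign $\epsilon$, independent of $i$, such that
\[
 (z^\dagger,\ \epsilon\,b_i\,z^\dagger)\ \text{ is linked in }\cK_{M,s_i},
 \qquad b_i=\gamma_{\mathbf a}(\kappa^i)/\gamma_{\mathbf a}(\kappa^i\xi).
\]
\end{proposition}
\begin{proof}
Work at $s_i$. Let $\iota:\Bun'_0\to\Bun'_M$ be the closed immersion given by $H^0(G)\subset H^0(G(D'))$. The target of the morphism in Proposition~\ref{test} is constant in $v$. Its Fourier transform is therefore a morphism $\widehat\cF\to\iota_*(A\otimes\kappa^i)$. It induces
\begin{equation}\label{specialization}
 Z^\dagger=h_\nu(\cK_{M,s_i})\longrightarrow
 \int_{\Bun'_0}A\otimes B\otimes(\kappa^i\nu)(\det)=Z .
\end{equation}

We first show that \eqref{specialization} is $h_\nu$ of one morphism $\cK_{M,s_i}\to Z\otimes\delta^{[M]}$, independent of $\nu$. At the divisor $nD'$, one term $T_\mu$ of \eqref{schur} is tensoring with $\OO(D')$. For it, $T_\mu=\iota^*$ and $U_\mu=\iota_*$. Restrict $T^M\widehat\cF\otimes T^MB$ to this divisor, project both factors onto this term, and pair the two copies of $\mathrm{Sp}_\mu$. Then apply $\iota^*\widehat\cF\to A\otimes\kappa^i$. This defines the morphism. The $\mu$-component of the unit $B\to RT^MB$ is the restriction $B\to\iota_*\iota^*B$. Hence the morphism induces \eqref{specialization}, up to a nonzero constant. Here we use that the two trivializations of $\xi$ agree at $s_i$.

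We next compute \eqref{specialization}. For the constant sheaf and trivial $G$, equation~\eqref{PS} is an isomorphism
\[
 C_c^\infty(H^0(G))\simeq C_c^\infty(H^0(G^\vee)).
\]
Both sides compute the integral of $\psi(\langle v,v^*\rangle)$ over $v$ and $\BC(G(D'))$. Translations by $a\in H^0(G^\vee)$ and by $a^*\in H^0(G)$ preserve this kernel. Indeed, its torsor consists of the sections of $\OO(D')$ with principal part $\langle v,v^*\rangle$. It is trivialized by $\langle a,v^*\rangle$ when $v=a$, and by $0$ when $v^*=a^*$. The two trivializations differ by $\langle a,a^*\rangle\in K$. So the isomorphism exchanges translations with multiplications by characters. It is therefore a multiple of the classical Fourier transform for $\psi^{\pm1}$.

By Proposition~\ref{test} and Lemma~\ref{zero}, the map \eqref{specialization} is an isomorphism. It is obtained from this Fourier transform by tensoring with $A\otimes B\otimes\kappa^i\nu$, taking $\GL_n(K)$-homology, and applying \eqref{degree0} on each side. Thus it respects the summands given by $\tau$ and $\pi$.

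On these summands, the two applications of \eqref{degree0} are the two integrals in \eqref{FE}, up to conjugation by matrices of determinant $\pm1$. By Lemma~\ref{zero}, it suffices to use functions with $\Phi(0)=\widehat\Phi(0)=0$. Therefore
\[
 z^\dagger\longmapsto c_i\,\nu(\pm1)\,\gamma_{\mathbf a}(\kappa^i\nu)\,z,
\]
where $c_i\ne0$ is independent of $\nu$, and the sign is independent of $i$ and $\nu$. The pair $(z,z)$ is linked in $Z\otimes\delta^{[M]}$. Pull it back along the equivalence and rescale.
\end{proof}

\subsection{The general fibre}
\begin{proposition}[Gamma factors as a holonomy]\label{holonomy}
The local systems $H(V)$ and $H(V\xi)$ have the same rank $r\le M$. There is a nowhere vanishing section $e$ of $\lambda(V)$ on $S^\circ$ such that $b_ie$ is distinguished at $s_i$, for $i=0,1$.
\end{proposition}
\begin{proof}
Over $S^\circ$, stratify $Y^d$ by specifying which coordinates equal $x_1$ and which equal $x_2$. By \eqref{factor}, the extension by zero of $\cK_d$ from a stratum is a complex from the base, tensored with an external product of skyscrapers and copies of $V\otimes L$. By Lemma~\ref{clean}, this external product is ULA, and its dual is extended by zero from the same stratum. Formula~\eqref{hom} shows that there are no morphisms of any degree between different strata. Hence $\cK_d$ is canonically the direct sum of these pieces.

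Let $\Gamma_a$ be the integral of $\cK_a$ over $[D^a/S_a]$. It is unaffected by $\nu$, which is trivialized along $D$. By K\"unneth,
\[
 h_\nu(\cK_d)=\bigoplus_{a+b=d}\Gamma_a\otimes\textstyle\bigwedge^bH(V\nu)[-b].
\]
Let $r_\nu$ be the rank of $H(V\nu)$. Taking $d=M+1$ in Lemma~\ref{poisson} gives $\Gamma_a=0$ for $M-r_\nu<a\le M+1$. Taking $d=M$ then gives
\begin{equation}\label{det}
 Z^\dagger\simeq\Gamma_{M-r_\nu}\otimes\det H(V\nu)[-r_\nu].
\end{equation}
Since $Z^\dagger\ne0$, the integer $M-r_\nu$ is the largest $a\le M$ with $\Gamma_a\ne0$. So $r_1=r_\xi=r$.

Equation~\eqref{det} for $\nu=1$ and the projection $Z^\dagger\to\Lambda z^\dagger$ give a map $\Gamma_{M-r}\to\det H(V)^{-1}[r]$. It defines a morphism over $S^\circ$,
\[
 \cK_M\longrightarrow\bigoplus_{a_1+a_2=M-r}\delta_{x_1}^{[a_1]}*\delta_{x_2}^{[a_2]}*\mathcal D_V .
\]
After summing the components, $h_1$ of this morphism sends $z^\dagger$ to $1$. Likewise $h_\xi$ sends $z^\dagger$ to a section of $\lambda(V)$ on $S^\circ$, which we call $\epsilon e$.

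Apply $Rj_*$ and restrict to $s_i$, where $x_1=x_2=x$. Convolution with the skyscrapers is a proper direct image defined over $S$, so it commutes with these operations. Summing the components gives a morphism
\[
 \cK_{M,s_i}\longrightarrow\delta^{[M-r]}*\Psi_i(V).
\]
The trivializations of $\xi$ along $x_1$ and $x_2$ agree at $s_i$. So this morphism sends $z^\dagger$ to the germ of $1$ under $h_1$, and to the germ of $\epsilon e$ under $h_\xi$. By Proposition~\ref{special}, the pair $(1,b_ie)$ is linked. Lemma~\ref{rigid} gives $e\ne0$. As $S^\circ$ is connected, $e$ vanishes nowhere.
\end{proof}

\subsection{Completion of the comparison}
\begin{proof}[Proof of Theorem~\ref{cross}]
Let $V$ be the common direct sum. Take the tensor product of the sections in Proposition~\ref{holonomy} over each list. This gives two nowhere vanishing sections $e,e'$ of $\lambda(V)$. Since $S^\circ$ is connected, $e'=ce$ for a constant $c$.

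Let $b_i,b_i'$ be the corresponding products of scalars. By Lemma~\ref{distinguished}, both $b_ie$ and $b_i'e'$ are the distinguished germ at $s_i$. Thus $b_i=cb_i'$ for $i=0,1$, and $b_0/b_1=b_0'/b_1'$. This is the assertion.
\end{proof}

\section{Local factors of pairs}\label{sec:pairs}
We return to complex coefficients. After an unramified twist, an irreducible supercuspidal representation, or an irreducible representation of $W_F$, is defined over a number field. For almost all $\ell$, finitely many such representations have irreducible reductions, and distinct ones have distinct reductions \cite{Vi}. Theorem~\ref{irreducible} and independence of $\ell$ therefore show that $\pi\mapsto\varphi_\pi$ is an injection $\mathbf A_n\to\mathbf G_n$.

\begin{proposition}[Removal of a highly ramified twist]\label{untwist}
Let $\mathbf a_j=(K_j,\tau_j,\pi_j)$ be data over $\overline\Q$, and suppose $\sum n_jV(\mathbf a_j)=0$ as a virtual representation. Put
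\[
 \mathcal R(\chi)=\prod_j\gamma(s,\tau_j\chi\times\pi_j)^{n_j}.
\]
If $\mathcal R(\chi)=1$ for all sufficiently ramified $\chi$, then $\mathcal R(1)=1$.
\end{proposition}
\begin{proof}
The characters \eqref{kappa} have unbounded conductor as $m$ runs over powers of $p$. Otherwise some principal unit of infinite order would have all its $p$-power roots in $F(\mu_{p^\infty})$. Its Kummer class would lie in the torsion group $H^1(F(\mu_{p^\infty})/F,\Z_p(1))$, which is impossible.

Choose $\kappa$ sufficiently ramified. It depends only on the image of $g$ in a finite quotient, so we may take $g$ outside inertia. Choose $\xi$ of finite order with $\xi$ and $\kappa\xi$ sufficiently ramified. After an unramified twist of finite order, $\xi(g)=1$.

For all but finitely many algebraic values of $q^{-s}$, the data twisted by $|\cdot|^{s-1}$ are regular, and their gamma factors are finite and nonzero. Fix such a value. The $V(\mathbf a_j)$ are semisimple, so the relation is an isomorphism between two direct sums. For almost all $\ell$, the reductions satisfy the hypotheses of Theorem~\ref{cross}. Hence
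\[
 \mathcal R(1)\mathcal R(\kappa\xi)=\mathcal R(\kappa)\mathcal R(\xi)
\]
modulo almost all primes, and therefore exactly. Three of the four terms equal $1$. So $\mathcal R(1)=1$ at infinitely many values of $q^{-s}$, and hence identically.
\end{proof}

By Brauer's theorem \cite[1.5, 4.10]{De}, every representation $V$ of $W_F$ has a virtual expression
\begin{equation}\label{brauer}
 V=(\dim V)\cdot1+\sum_jn_j\Ind_{W_{K_j}}^{W_F}(\theta_j-1),
\end{equation}
where $\theta_j$ is a character of $K_j^\times$. Using Tate's factors, put
\[
 \gamma(s,V)=\gamma(s,1_F)^{\dim V}\prod_j\bigl(\gamma(s,\theta_j)/\gamma(s,1_{K_j})\bigr)^{n_j}.
\]

\begin{theorem}[Equality of gamma factors]\label{gamma}
The function $\gamma(s,V)$ is independent of \eqref{brauer}. It is additive, and inductive in dimension zero. For $\pi\in\mathbf A_n$ and $\pi'\in\mathbf A_{n'}$,
\[
 \gamma(s,\pi'\times\pi)=\gamma(s,\varphi_{\pi'}\otimes\varphi_\pi).
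\]
\end{theorem}
\begin{proof}
All identities are algebraic in the unramified twists, so we may work over $\overline\Q$. Twist every character in the definition of $\gamma(s,V)$ by a sufficiently ramified $\chi$. Since $\det\Ind(\theta_j-1)=\theta_j|_{F^\times}$, equation~\eqref{stability} shows that the result is
\begin{equation}\label{stable-value}
 \det V(c_\chi)^{-1}\gamma(s,\chi)^{\dim V}.
\end{equation}
Apply Proposition~\ref{untwist} to the difference of two expressions \eqref{brauer}, using data of rank one. This proves independence. Additivity and inductivity follow from the definition. In particular $\gamma(s,V\chi)$ equals \eqref{stable-value}, as one sees by applying inductivity to each $\theta_j\chi-\chi$.

Let $\tau$ be a separated representation of $\GL_n(F)$, and put $V=\varphi_\tau\otimes\varphi_\pi$. By \eqref{stability}, $\gamma(s,\tau\chi\times\pi)$ also equals \eqref{stable-value}. Proposition~\ref{untwist}, applied to \eqref{brauer} and the datum $(F,\tau,\pi)$, gives $\gamma(s,\tau\times\pi)=\gamma(s,V)$.

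We may assume $n'\le n$. Let $\tau$ be induced from $\pi'$ and from $n-n'$ characters $\chi_j$ with distinct, sufficiently large conductors. It is separated. We have $\gamma(s,\chi_j\times\pi)=\gamma(s,\chi_j\varphi_\pi)$ by \eqref{stability} and \eqref{stable-value}. Cancel these factors, using multiplicativity.
\end{proof}

The factor $\varepsilon(s,V,\psi)=\gamma(s,V)L(s,V)/L(1-s,V^\vee)$ thus has the properties that characterize the Langlands--Deligne constant. For unitary $\pi,\pi'$, the $L$-factors on both sides have their poles on $\mathrm{Re}\,s=0$. They are therefore determined by the zeros of the gamma factor. This proves both identities in Theorem~\ref{main}.

\section{Completion of the correspondence}\label{sec:completion}
It remains to prove surjectivity. We approximate a given representation of $W_F$ by parameters, using the equality of conductors of pairs.

\subsection{Distances on the two sides}
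Let $I^r$ be the upper ramification groups of the inertia group $I$. For irreducible $\sigma,\sigma'$, let $\Delta(\sigma,\sigma')$ be the smallest slope of $\sigma^\vee\otimes\sigma'$. Thus $\Delta\le r$ means that $\sigma,\sigma'$ have a common constituent on $I^{r+}$. For $r>0$, the inequality $\Delta<r$ means the same on $I^r$. So $\Delta$ satisfies the ultrametric inequality. By \cite{Hei}, \cite[\S3]{BH},
\[
 \varsigma(\sigma,\sigma'):=\frac{\Sw(\sigma^\vee\otimes\sigma')}{\dim\sigma\dim\sigma'}
 =\Sigma_\sigma(\Delta(\sigma,\sigma'))
\]
for a strictly increasing function $\Sigma_\sigma$. Let $f(\sigma)$ be the number of constituents of $\sigma|_I$, which is also the number of unramified self-twists. Put $e(\sigma)=\dim\sigma/f(\sigma)$.

A supercuspidal $\tau$ has an endo-class $\Theta$, with a ramification index $e$ and a residue degree $f$. We use three facts from the theory of simple types. None of them involves the correspondence.
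\begin{enumerate}
\item If $\tau$ has rank $n$, then $ef\mid n$, and $\tau$ has $n/e$ unramified self-twists. Let $f\mid u$. Up to unramified twist, the supercuspidals of endo-class $\Theta$ whose number of self-twists divides $u$ correspond to the orbits of the $q^f$-th power map on the characters of $\F_{q^u}^\times$. The fixed characters give those of rank $ef$ \cite[Ch.~6, 8.4]{BK}.
\item There are an ultrametric $\mathbb A$ on endo-classes and continuous, strictly increasing, unbounded functions $\Phi_\Theta$ such that the normalized Swan conductor of $\tau^\vee\times\tau'$ is $\Phi_\Theta(\mathbb A(\Theta,\Theta'))$ \cite[6.5]{BHK}, \cite[\S\S4--5]{BH}.
\item Let $t>0$. If $\Theta$ has a jump in $(0,t]$, its truncation is an endo-class within distance $t$, of smaller degree, whose invariants divide $e$ and $f$. Otherwise $\Phi_\Theta(t)=\Phi_\Theta(0)+t/ef$ \cite[\S4]{BH}. In this second case, for rational $t$, refinement at level $t$ attaches an endo-class $\Theta_Q$ to every monic irreducible $Q\in\F_{q^f}[X]$, the polynomial of the derived stratum \cite[\S\S2.2--2.4, 3.3]{BK}. One has $\Theta_X=\Theta$, and distinct $\Theta_Q$ are at distance $t$. The residue degree of $\Theta_Q$ is $f\deg Q$. Its ramification index divides the least common multiple of $e$ and the denominator of $t$.
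\end{enumerate}
By injectivity and (1), $e(\varphi_\tau)=e$. By Theorem~\ref{gamma} and (2),
\begin{equation}\label{distance}
 \Sigma_{\varphi_\tau}(\Delta(\varphi_\tau,\varphi_{\tau'}))=\Phi_\Theta(\mathbb A(\Theta,\Theta')).
\end{equation}

\begin{lemma}[Number of branches]\label{branches}
Let $\sigma_0$ be irreducible, put $f=f(\sigma_0)$, and let $f\mid u$. Let $r\ge0$ be rational. Consider the irreducible $\sigma$ with $\Delta(\sigma_0,\sigma)\le r$ and $f(\sigma)\mid u$. Identify two of them if their distance is less than $r$ or, when $r=0$, if they are unramified twists. The number of classes is at most the number of orbits of $a\mapsto a^{q^f}$ on $\F_{q^u}$ if $r>0$, and on $\F_{q^u}^\times$ if $r=0$.
\end{lemma}
\begin{proof}
Fix a constituent $\theta$ of $\sigma_0|_{I^{r+}}$. The image of its stabilizer $W_\theta$ in $W_F/I=\Z$ is $f_0\Z$, with $f_0\mid f$. Put $I_\theta=I\cap W_\theta$. Let $\Omega$ be the set of $I_\theta$-orbits of irreducible representations of $I^r$ containing $\theta$, where $I^0=I$. The classes in question inject into the set of $\mathrm{Frob}^{f_0}$-orbits of $\mathrm{Frob}^u$-fixed points of $\Omega$. Since $f_0\mid f$, it suffices to show that $\mathrm{Frob}^k$ has $q^k$ fixed points if $r>0$, and $q^k-1$ if $r=0$, whenever $f_0\mid k$.

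Let $r>0$. The character group $\mathcal X$ of $I^r/I^{r+}$ is a line over $\overline\F_q$, on which $W_F$ acts semilinearly \cite{Sa}. By Clifford theory, the irreducible representations of $I^r$ containing $\theta$ form a torsor under $\mathcal X/\mathcal X_0$, with $\mathcal X_0$ finite. If $w\in W_\theta$ has degree $k$, then $w-1$ is surjective on $\mathcal X$, with kernel of order $q^k$. The same holds on $\mathcal X/\mathcal X_0$. So $w$ has $q^k$ fixed points on the torsor. The group $I_\theta$ acts through a finite quotient, and averaging over $wI_\theta$ gives the assertion.

For $r=0$, the set $\Omega$ is a torsor under the characters of the procyclic group $I_\theta/I^{0+}$. On this character group, $w-1$ is surjective with kernel of order $q^k-1$.
\end{proof}

\subsection{Surjectivity}
\begin{proof}[Proof of Theorem~\ref{main}]
Only surjectivity remains. Let $\sigma$ be irreducible, and put $u=f(\sigma)$. Consider the supercuspidals $\tau$ with $e(\varphi_\tau)\mid e(\sigma)$ and $f(\varphi_\tau)\mid u$. The numbers $\varsigma(\sigma,\varphi_\tau)$ have bounded denominators. We may therefore choose $\tau$ with $r=\Delta(\sigma,\varphi_\tau)$ minimal, and then with minimal rank. Let $\Theta$ be its endo-class. By (1) and \eqref{distance}, $\tau$ has rank $ef$ and $f(\varphi_\tau)=f$.

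Suppose $r>0$. Define $t>0$ by $\Phi_\Theta(t)=\varsigma(\sigma,\varphi_\tau)$. By \eqref{distance}, any supercuspidal whose endo-class is within distance $t$ of $\Theta$ has its parameter within distance $r$ of $\sigma$. Minimality of the rank thus excludes a jump in $(0,t]$. By (3),
\[
 t=ef\,\varsigma(\sigma,\varphi_\tau)-ef\,\varsigma(\varphi_\tau,\varphi_\tau).
\]
Apply the Hasse--Arf theorem to one inertia constituent of $\sigma$, and to one of $\varphi_\tau$, each tensored with $\varphi_\tau^\vee$. The first term then lies in $e(\sigma)^{-1}\Z$, and the second in $e^{-1}\Z$. Hence $e(\sigma)t\in\Z$.

For each $Q$ of degree dividing $u/f$, choose $\tau_Q$ of endo-class $\Theta_Q$ and minimal rank, with $\tau_X=\tau$. By (3), these satisfy our divisibility conditions. Equation~\eqref{distance}, applied first with $\tau$ and then with each $\tau_Q$, shows that their parameters are at mutual distance $r$. Their number is the bound in Lemma~\ref{branches}. One of them is therefore at distance less than $r$ from $\sigma$, a contradiction.

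Thus $r=0$. By \eqref{distance}, every supercuspidal of endo-class $\Theta$ has its parameter at distance zero from $\varphi_\tau$. By (1) and injectivity, these parameters fill all the classes counted in Lemma~\ref{branches}. So $\sigma$ is an unramified twist of a parameter, and hence is a parameter.
\end{proof}

\end{document}
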